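# Finite subgroups of the Grothendieck–Teichmüller group

Claude

*Autonomous unpublished manuscript*

**Abstract.** By a theorem of Artin and Schreier, a non-trivial finite subgroup of the absolute Galois group of $\mathbb Q$ is generated by a complex conjugation. We prove the same statement for the profinite Grothendieck–Teichmüller group $\widehat{GT}$. The main step is a fixed point theorem for automorphisms of prime order of the profinite fundamental group of a punctured sphere. It comes from combining a resolution by permutation modules with Poincaré duality, as in the algebraic duality resolution for the Morava stabilizer group. We also show that the profinite Grothendieck–Teichmüller monoid is a group.

## 1 Introduction

Let $G_{\mathbb Q}$ be the absolute Galois group of the rational numbers. Drinfeld [Dr] defined a profinite group $\widehat{GT}$ by explicit equations in braid groups. His work, together with that of Belyi [Bel] and Ihara [Ih], gives an embedding
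$$G_{\mathbb Q}\hookrightarrow \widehat{GT}.$$
The central problem of the subject is to decide whether this map is onto. One way to test this is to ask whether the known group-theoretic properties of $G_{\mathbb Q}$ hold for $\widehat{GT}$. Questions of this kind are collected by Lochak and Schneps in [LS2].

Two of the oldest such properties concern complex conjugation. It generates its own centralizer in $G_{\mathbb Q}$, and up to conjugacy it is the only non-trivial element of finite order. Lochak and Schneps [LS1] established the first property for $\widehat{GT}$. To our knowledge, the second has remained open, and this paper proves it.

The argument of [LS1] uses a theorem of Scheiderer to study automorphisms of finite order that come from discrete groups, where the fixed points can be read off from geometry. An arbitrary torsion element of $\widehat{GT}$ comes with no discrete model. Its fixed points must be found by homological means.

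Our method is taken from the algebraic duality resolution of Goerss, Henn, Mahowald and Rezk, as constructed at the prime $2$ by Beaudry [Be]. That resolution concerns a profinite group $G$ which is an extension of a finite group by a Poincaré duality group. Its last term is identified in [Be, Section 3.1] by computing $H^3(G,\mathbb Z_2[[G/F]])$, for a finite subgroup $F$, in two ways. One computation uses duality, and the other uses the permutation resolution and the conjugacy classes of finite subgroups. We make the same double computation for an extension of a group of order two by the fundamental group of a punctured sphere. In [Be], the finite subgroups are known and they determine the resolution. Here, the comparison determines the fixed points of an unknown involution.

### 1.1 Background and notation

Subgroups of profinite groups are closed and homomorphisms are continuous. For $\lambda\in\widehat{\mathbb Z}$, we write $\lambda_p$ for its component in $\mathbb Z_p$, and we call $\lambda$ *odd* if $\lambda_2$ is a unit.

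Let $\widehat F_2$ be the free profinite group on $x$ and $y$. The *Grothendieck–Teichmüller monoid* consists of the pairs $(\lambda,f)$, with $\lambda$ odd and $f$ in the commutator subgroup $\widehat F_2'$, that satisfy Drinfeld's pentagon and hexagon equations (see Section 2.1). Such a pair acts on $\widehat F_2$ by
$$x\mapsto x^\lambda,\qquad y\mapsto f^{-1}y^\lambda f. \tag{1.1.1}$$
The group $\widehat{GT}$ consists of the invertible elements of this monoid. It has a character $\chi(\lambda,f)=\lambda$. Complex conjugation is the element
$$\iota=(-1,1).$$

A *punctured sphere group* is the profinite completion $\Pi$ of
$$\langle x_1,\dots,x_k\mid x_1\cdots x_k=1\rangle,\qquad k\ge 3.$$
A *cusp of type $i$* is a conjugate of the closed subgroup generated by $x_i$. An automorphism $s$ of $\Pi$ is *peripheral with multiplier* $\lambda\in\widehat{\mathbb Z}^\times$ if, for some permutation $\rho$, each $s(x_i)$ is conjugate to $x_{\rho(i)}^\lambda$. Such an automorphism permutes the cusps. It *fixes* the cusp $c$ if $s(c)=c$.

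### 1.2 Statement of the results

Our main result is an Artin–Schreier theorem for $\widehat{GT}$.

**Theorem 1.2.1.** *Every non-trivial finite subgroup of $\widehat{GT}$ is conjugate in $\widehat{GT}$ to $\{1,\iota\}$.*

The homological input is the next theorem. It says that an automorphism of prime order which fixes a cusp behaves like a reflection in an arc.

**Theorem 1.2.2.** *Let $s$ be a peripheral automorphism of prime order $p$ of a punctured sphere group $\Pi$. Suppose that $s$ fixes a cusp. Then:*

*(a) $p=2$ and the multiplier of $s$ is $-1$;*

*(b) $s$ fixes exactly two cusps;*

*(c) $s$ fixes no non-trivial element of $\Pi$.*

Given an involution $\sigma$ in $\widehat{GT}$, we use Theorem 1.2.2 to construct a solution $\phi$ of Drinfeld's equations with $\sigma\phi=\phi\iota$. The construction does not show that $\phi$ is invertible. This turns out to be automatic.

**Theorem 1.2.3.** *Every element of the profinite Grothendieck–Teichmüller monoid is invertible.*

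Theorem 1.2.1 has two immediate applications. Let $\widehat\Gamma_{0,m}$ be the profinite fundamental group of the moduli space $M_{0,m}(\mathbb C)$ of $m$ ordered points on the sphere.

**Corollary 1.2.4.** *For $m\geq5$, every finite subgroup of $\mathrm{Out}(\widehat\Gamma_{0,m})$ is conjugate into the group $\langle\iota\rangle\times\mathfrak S_m$ induced by complex conjugation and the permutations of the points.*

**Corollary 1.2.5.** *For $p$ odd, every class of positive degree in $H^*(\widehat{GT},\mathbb F_p)$ is nilpotent. For $p=2$, restriction to $\langle\iota\rangle$ identifies the quotient of $H^*(\widehat{GT},\mathbb F_2)$ by its nilradical with a polynomial ring on one class of degree one.*

**Remark 1.2.6.** We do not show that the conjugating element in Theorem 1.2.1 lies in $G_{\mathbb Q}$. Since $\iota$ generates its own centralizer, that statement would be equivalent to $G_{\mathbb Q}=\widehat{GT}$.

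### 1.3 Organization of the paper

Section 2 describes $\widehat{GT}$ in terms of parenthesized braids and proves Theorem 1.2.3. In Section 3, we construct the resolution, compare it with Poincaré duality and prove Theorem 1.2.2. Section 4 contains the proofs of Theorem 1.2.1 and its corollaries. The results on profinite groups that we quote are stated in the appendix, Section 5.

## 2 The structure of the Grothendieck–Teichmüller group

### 2.1 A presentation by parenthesized braids

Let $T$ be a finite set of letters. A *word* on $T$ is a fully parenthesized product in which each letter occurs once. Let $\mathcal B(T)$ be the profinite completion of the groupoid whose objects are these words and whose morphisms are the braids joining equal letters. The group $\mathrm{Aut}(w)$ of a word on $n$ letters is the profinite pure braid group $\widehat P_n$. We compose morphisms from right to left.

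The groupoids $\mathcal B(T)$ form an operad. Letters can be relabeled, and a braid $h$ can be substituted for the strand $t$ of a braid $g$, giving $g\circ_t h$. Substituting the empty word deletes the strand $t$, and we denote this functor by $d_t$.

Let $\alpha\colon(12)3\to1(23)$ be the trivial braid. The morphisms of $\mathcal B(\{1,2\})$ with source $12$ are the powers $\beta^\nu$ of the positive half twist, for $\nu\in\widehat{\mathbb Z}$. The target of $\beta^\nu$ is $21$ if $\nu$ is odd and $12$ otherwise. Exponents add under composition. Subscripts, as in $\alpha_{u,v,w}$ or $\beta^\nu_{u,v}$, indicate that words have been substituted for the letters. We use the same symbol when such a braid is applied to a subword.

By an *endomorphism* of $\mathcal B$ we mean a continuous map of operads that is the identity on objects.

**Theorem 2.1.1** (Drinfeld [Dr, Section 4]; see Fresse [Fr, Theorem 6.2.4] and Horel [Ho]). *The assignment $\phi\mapsto(\phi(\alpha),\phi(\beta))$ is a bijection from the endomorphisms of $\mathcal B$ to the pairs $(A,\beta^\mu)$, with $A\colon(12)3\to1(23)$ and $\mu$ odd, that satisfy the following equations:*
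$$d_tA=\mathrm{id}\quad(t=1,2,3),\tag{U}$$
$$A_{1,2,34}\,A_{12,3,4}=A_{2,3,4}\,A_{1,23,4}\,A_{1,2,3},\tag{P}$$
$$\beta^{\pm\mu}_{1,23}=A^{-1}_{2,3,1}\,\beta^{\pm\mu}_{1,3}\,A_{2,1,3}\,\beta^{\pm\mu}_{1,2}\,A^{-1}_{1,2,3}.\tag{H$_\pm$}$$

We call $\mu$ the *multiplier* of $\phi$. To recover the notation of Section 1.1, embed $\widehat F_2$ in $\mathrm{Aut}((12)3)$ by $x=\beta^2_{1,2}$ and $y=\alpha^{-1}\beta_{2,3}^2\alpha$, and write $A=\alpha f$. Equation (U) says that $f\in\widehat F_2'$. The monoid of endomorphisms of $\mathcal B$ is then the Grothendieck–Teichmüller monoid, and its action on $\widehat F_2$ is (1.1.1). In particular,
$$\iota(\alpha)=\alpha,\qquad \iota(\beta)=\beta^{-1}.$$

### 2.2 The punctured sphere subgroups

Let $w$ be a word on $n\ge3$ letters and let $t$ be one of them. Define $\Pi_{w,t}$ by the exact sequence
$$1\to\Pi_{w,t}\to\mathrm{Aut}(w)\xrightarrow{d_t}\mathrm{Aut}(d_tw)\to1.\tag{2.2.1}$$
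The corresponding sequence of discrete groups is split with finitely generated kernel, so it stays exact after completion. Hence $\Pi_{w,t}$ is a punctured sphere group. Its generators $x_j$ are the loops of the strand $t$ around the other letters $j$ and around $j=\infty$.

Some cusps are visible in the word $w$.

- If $(jt)$ or $(tj)$ is a subword of $w$, the full twist $\beta^2$ on this subword generates a cusp of type $j$.
- If $w=ut$, then $\beta^2_{u,t}$ generates a cusp of type $\infty$.

In both cases the full twist is conjugate to $x_j^{\pm1}$.

**Lemma 2.2.1.** *(a) Conjugation by any morphism $w\to w'$ carries $x_j\in\Pi_{w,t}$ to a conjugate of $x_j$ in $\Pi_{w',t}$.*

*(b) An endomorphism $\phi$ of $\mathcal B$ with multiplier $\mu$ preserves $\Pi_{w,t}$, and $\phi(x_j)$ is conjugate in $\Pi_{w,t}$ to $x_j^\mu$.*

*Proof.* A discrete braid acts through an orientation-preserving homeomorphism that respects the labels of the punctures, so (a) holds for it. Conjugacy classes in a profinite group are closed, so (a) holds in general.

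The map $\phi$ commutes with $d_t$ and therefore preserves its kernel. Choose $g\colon w\to w'$ such that a cusp of type $j$ is visible in $w'$, with generator $\gamma$. Then $\phi(g^{-1}\gamma g)=\phi(g)^{-1}\gamma^\mu\phi(g)$. Part (b) follows by applying (a) to $g$ and to $\phi(g)$. ∎

Let $z_w\in\mathrm{Aut}(w)$ be the full twist on all strands. It is central.

**Lemma 2.2.2.** *If $\phi$ has multiplier $\mu$, then $\phi(z_w)=z_w^\mu$.*

*Proof.* For $w=uv$, the element $z_w$ is the product of the commuting elements $z_u$, $z_v$ and $\beta^2_{u,v}$. Use induction on the length of $w$. ∎

The group $\Pi_{(12)3,2}$ is the copy of $\widehat F_2$ from Section 2.1. The group $\widehat{GT}$ acts faithfully on it. Indeed, if (1.1.1) is the identity, then $\lambda=1$ and $f$ centralizes $y$. By Lemma 5.1.1, $f$ is a power of $y$, and so $f=1$ because $f\in\widehat F_2'$.

### 2.3 Invertibility

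We can now prove Theorem 1.2.3. The analogous statement for the topological little cubes operads is due to Horel, Krannich and Kupers [HKK].

*Proof of Theorem 1.2.3.* Let $\phi$ be an endomorphism of $\mathcal B$ with multiplier $\mu$. We first show that $\mu$ is a unit.

Suppose that $\mu=\ell\nu$ for a prime $\ell$ and some $\nu\in\widehat{\mathbb Z}$. Fix a word $w$ on $\ell$ letters. The morphisms from $w$ to its relabelings form a copy of the profinite braid group $\widehat B_\ell$. The map $\phi$ induces an endomorphism of this group which commutes with the projection to $\mathfrak S_\ell$.

Let $\delta$ be the product of the standard generators of $B_\ell$. It maps to an $\ell$-cycle and satisfies $\delta^\ell=z_w$. By Lemma 2.2.2,
$$\big(\phi(\delta)z_w^{-\nu}\big)^\ell=z_w^{\mu-\ell\nu}=1.$$
The element $\phi(\delta)z_w^{-\nu}$ is non-trivial, since it also maps to an $\ell$-cycle. But $\widehat B_\ell$ is torsion free (Section 5.1). Therefore $\mu$ is a unit.

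Next, we show that $\phi$ maps each group $\Pi=\Pi_{w,t}$ onto itself. Let $U$ be an open subgroup of $\Pi$ containing $\phi(\Pi)$, and let $Y$ be the corresponding finite cover of the punctured sphere. By Lemma 2.2.1, each $\phi(x_j)$ generates a cusp, and this cusp lies in $U$. It determines a puncture $y_j$ of $Y$ which is unramified over the puncture $j$.

The product of the $\phi(x_j)$ is trivial. Hence the loops around the punctures $y_j$ sum to zero in $H_1(U,\mathbb F_2)=H_1(Y,\mathbb F_2)$. The only non-empty set of punctures of $Y$ with this property is the set of all of them. So $y_j$ is the only puncture above $j$. Since it is unramified, the cover has degree one and $U=\Pi$.

Thus $\phi$ is surjective on $\Pi$. It is then bijective, because $\Pi$ is a finitely generated profinite group. The map $\phi$ is also bijective on $\mathrm{Aut}(12)$. By (2.2.1) and induction, it is bijective on every $\mathrm{Aut}(w)$. The groupoids $\mathcal B(T)$ are connected, so $\phi$ is an automorphism. ∎

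## 3 The duality resolution

This section proves Theorem 1.2.2. It is a profinite counterpart of Smith theory for Poincaré duality spaces, for which see Chang and Skjelbred [CS].

Let $\Pi$ be a punctured sphere group and let $I_i$ be the cusp generated by $x_i$. By Lemma 5.1.1, the set of cusps is the profinite $\Pi$-set
$$\mathcal C=\coprod_{i=1}^k\Pi/I_i.$$
A peripheral automorphism $s$ acts continuously on $\mathcal C$. If $s$ has multiplier $\lambda$ and fixes a cusp $c$, then it acts on $c$ by raising to the power $\lambda$. This again follows from Lemma 5.1.1, since an element that conjugates one generator of $c$ to another lies in $c$.

In Sections 3.1 and 3.2, we assume that $s^2=1$ and $\lambda_2=-1$. We let
$$S=\langle s\rangle,\qquad \Delta=\Pi\rtimes S.$$

### 3.1 The resolution

**Proposition 3.1.1.** *The group $\Delta$ has finitely many conjugacy classes of subgroups of order two. Let $S=S_1,\dots,S_r$ represent them, and let $C_i$ be the centralizer of $S_i$ in $\Pi$. There is an exact sequence of profinite $\mathbb Z_2[[\Delta]]$-modules*
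$$0\to P_2\to P_1\to\bigoplus_{i=1}^r\mathbb Z_2[[\Delta/(S_i\times C_i)]]\xrightarrow{\ \varepsilon\ }\mathbb Z_2\to0,$$
*where $\varepsilon$ is the augmentation and $P_1$ and $P_2$ are projective. Consequently, for every profinite $\mathbb Z_2[[\Delta]]$-module $A$,*
$$H^n(\Delta,A)\cong\bigoplus_{i=1}^rH^n(S_i\times C_i,A)\qquad(n\ge3).\tag{3.1.1}$$

*Proof.* The group $\Pi$ is free of finite rank. Hence $\Delta$ has virtual cohomological dimension one, its finite subgroups have order at most two, and $H^n(\Delta,A)$ is finite for finite $A$. The normalizer of $S_i$ is $S_i\times C_i$.

Apply Theorem 5.1.2. For finite $A$ and $n\ge2$, the group $H^n(\Delta,A)$ is a finite dense subgroup of $\prod_iH^n(S_i\times C_i,A)$, so it is the whole product. For $A=\mathbb F_2$ no factor is zero, so there are finitely many factors.

Let $N$ be the kernel of $\varepsilon$. By Shapiro's lemma and the long exact sequence, $\mathrm{Ext}^n_{\mathbb Z_2[[\Delta]]}(N,A)=0$ for all finite $A$ and all $n\ge2$. Therefore $N$ has projective dimension at most one, which gives the resolution. The same long exact sequence, now with profinite coefficients, gives (3.1.1). ∎

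### 3.2 The duality

A second permutation module comes from the cusps. Define the $\mathbb Z_2[[\Delta]]$-module $J$ by
$$0\to J\to\mathbb Z_2[[\mathcal C]]\to\mathbb Z_2\to0.\tag{3.2.1}$$
For a $\Delta$-module $A$, let $A^-$ be its twist by the sign character of $\Delta/\Pi$. Let
$$M=\mathbb Z_2[[\Delta/S]].$$
This is $\mathbb Z_2[[\Pi]]$, with $\Pi$ acting by left multiplication and $s$ acting by the given automorphism.

**Lemma 3.2.1.** *There is an isomorphism of $S$-modules $H^1(\Pi,M^-)\cong J$. Further, $H^j(\Pi,M^-)=0$ for $j\ne1$.*

*Proof.* The vanishing for $j\geq 2$ holds because $\Pi$ is free. For $j=0$, it is Lemma 5.2.2.

The sequence (3.2.1) gives an exact sequence
$$0\to H_1(\Pi,J)\to\bigoplus_iH_1(I_i,\mathbb Z_2)\to H_1(\Pi,\mathbb Z_2).$$
Hence $H_1(\Pi,J)$ is free of rank one over $\mathbb Z_2$. It has a generator $[\Pi]$ that maps to $\sum_i[x_i]$, and so
$$s[\Pi]=\lambda_2[\Pi]=-[\Pi].$$

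For a profinite $\mathbb Z_2[[\Pi]]$-module $A$, consider the cap product
$$-\cap[\Pi]\colon H^1(\Pi,A)\to H_0(\Pi,A\,\widehat\otimes\,J).\tag{3.2.2}$$
Let $Y$ be the sphere with $k$ open discs removed, and suppose first that $A$ is finite. Free groups are good, so the source of (3.2.2) is $H^1(Y;A)$. By (3.2.1), Shapiro's lemma and the five lemma, the target is $H_1(Y,\partial Y;A)$. Under these identifications, (3.2.2) is the Poincaré–Lefschetz duality isomorphism. Both sides commute with inverse limits, so (3.2.2) is an isomorphism for all $A$.

Take $A=M^-$. The map $g\otimes j\mapsto g^{-1}j$ identifies the target with $J^-$ as an $S$-module. The cap product is natural and $s[\Pi]=-[\Pi]$. The two signs cancel, so the source is isomorphic to $J$. ∎

We now compare the resolution with the duality. Let $C=C_1$ be the subgroup of $\Pi$ fixed by $s$, and let $\mathcal C^s$ be the set of fixed cusps.

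**Theorem 3.2.2.** *If $\mathcal C^s$ is not empty, there is an isomorphism*
$$\ker\big(\mathbb F_2[[\mathcal C^s]]\to\mathbb F_2\big)\cong\mathbb F_2[[C]]^{C}.$$

*Proof.* We show that both sides are isomorphic to $H^3(\Delta,M^-)$.

By Lemma 3.2.1, the Hochschild–Serre spectral sequence for the normal subgroup $\Pi$ has a single row. Hence
$$H^3(\Delta,M^-)\cong H^2(S,J).$$
A fixed cusp splits (3.2.1) as a sequence of $S$-modules. By Lemma 5.2.1, $H^2(S,J)$ is therefore the kernel of $\mathbb F_2[[\mathcal C^s]]\to\mathbb F_2$.

On the other hand, (3.1.1) expresses $H^3(\Delta,M^-)$ as the sum of the groups $H^3(S_i\times C_i,M^-)$. Consider the spectral sequence
$$H^j\big(C_i,H^m(S_i,M^-)\big)\Longrightarrow H^{j+m}(S_i\times C_i,M^-).$$
It is concentrated in the columns $j=0,1$, because $C_i$ is a closed subgroup of a free profinite group. The sign character is non-trivial on each $S_i$, so Lemma 5.2.1 gives
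$$H^2(S_i,M^-)=0,\qquad H^3(S_i,M^-)\cong\mathbb F_2[[(\Delta/S)^{S_i}]].$$
For $i\ne1$ the set $(\Delta/S)^{S_i}$ is empty, since $S_i$ is not conjugate to $S$. For $i=1$ it is $(S\times C)/S\cong C$. Therefore
$$H^3(\Delta,M^-)\cong H^0(C,\mathbb F_2[[C]]).\qquad∎$$

### 3.3 Automorphisms of prime order

We return to an arbitrary prime $p$. The case not covered by Section 3.2 is ruled out by the next lemma.

**Lemma 3.3.1.** *Let $s$ be a peripheral automorphism of $\Pi$ with $s^p=1$ and $\lambda_p=1$. If $s$ fixes a cusp $c$, then $s=1$.*

*Proof.* Let $U$ be a characteristic open subgroup of $\Pi$. Let $\overline Y$ be the closed surface obtained from the corresponding cover by filling in the punctures. We take $U$ small enough that the genus $g$ of $\overline Y$ is at least two.

Let $F$ be the maximal pro-$p$ quotient of $U$ in which $U\cap c'$ becomes trivial for every cusp $c'$ outside the $U$-orbit of $c$. It is the pro-$p$ fundamental group of $\overline Y$ with one point removed. Thus $F$ is free pro-$p$, and it has a basis $a_1,b_1,\dots,a_g,b_g$ such that the image of $U\cap c$ is generated by
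$$v=[a_1,b_1]\cdots[a_g,b_g].$$
The automorphism $s$ acts on $F$, and it fixes $v$ because $\lambda_p=1$.

By Theorem 5.1.3, there is a retraction of $F$ onto the fixed subgroup $F^s$. It induces an idempotent endomorphism $\pi$ of
$$H=F^{\mathrm{ab}}=H_1(\overline Y,\mathbb Z_p).$$
The second lower central quotient of $F$ is $\Lambda^2H$, and the image of $v$ there is $\omega=\sum a_i\wedge b_i$. So $\pi$ fixes $\omega$, and hence also the non-zero element $\omega^g$ of $\Lambda^{2g}H$. It follows that $\det\pi=1$, and so $\pi$ is the identity. Thus $F^s$ maps onto $H$, and $s$ acts trivially on $H$.

Consequently, for $\gamma\in\Pi$, the elements $\gamma$ and $s(\gamma)$ act on $H$ in the same way. The deck group $\Pi/U$ acts faithfully on $H$, by Hurwitz's theorem, since $g\ge2$. Therefore $s(\gamma)\equiv\gamma$ modulo $U$. The subgroups $U$ under consideration have trivial intersection, so $s=1$. ∎

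*Proof of Theorem 1.2.2.* The multiplier satisfies $\lambda^p=1$, and $\lambda_p\ne1$ by Lemma 3.3.1. Hence $p=2$ and $\lambda_2=-1$, so Theorem 3.2.2 applies. By Lemma 5.2.2, the space $\mathbb F_2[[C]]^C$ has dimension at most one. Therefore $s$ fixes at most two cusps.

The group $C$ permutes the fixed cusps. Suppose that there is only one, say $c$. Then $C$ is contained in $c$. The automorphism $s$ inverts the $2$-primary part of $c\cong\widehat{\mathbb Z}$, so every finite quotient of $C$ has odd order. By Lemma 5.2.2, $\mathbb F_2[[C]]^C$ is then non-zero. This contradicts Theorem 3.2.2, and (b) follows.

A subgroup of index at most two in $C$ lies in both fixed cusps, so it is trivial by Lemma 5.1.1. Since $\Pi$ is torsion free, $C=1$. This is (c).

Finally, let $\gamma$ generate a fixed cusp. Since $\lambda^2=1$, the element $\gamma^{\lambda+1}$ is fixed by $s$. By (c), $\lambda=-1$. ∎

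## 4 Elements of finite order

Throughout Sections 4.1 to 4.3, $\sigma$ is an element of $\widehat{GT}$ of prime order. We construct from $\sigma$ a pair $(A,\beta^\mu)$ as in Theorem 2.1.1.

### 4.1 Fixed braids

**Lemma 4.1.1.** *The element $\sigma$ has order two and $\chi(\sigma)=-1$.*

*Proof.* The action of $\sigma$ on $\Pi_{(12)3,2}$ is non-trivial, as noted at the end of Section 2.2. It is peripheral with multiplier $\chi(\sigma)$ by Lemma 2.2.1, and it fixes the cusp generated by $\beta^2_{1,2}$. Apply Theorem 1.2.2(a). ∎

**Lemma 4.1.2.** *There is at most one $\sigma$-fixed morphism between two given words. If there is one, the letters occur in the same order in both words.*

*Proof.* Since $\sigma(\beta^\nu)=\beta^{-\nu}$, the only fixed morphisms on two letters are the identities. The second claim follows by deleting all but two strands.

For the first claim, it suffices to show that a fixed element $g$ of $\mathrm{Aut}(w)$ is trivial. We use induction on the length of $w$, which we may assume is at least three. Choose a subword $(jt)$ consisting of two letters. By induction $d_tg$ is trivial, so $g\in\Pi_{w,t}$. On this group, $\sigma$ is a peripheral involution which fixes the cusp generated by $\beta^2_{j,t}$. By Theorem 1.2.2(c), $g=1$. ∎

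### 4.2 The associator

**Proposition 4.2.1.** *There is a $\sigma$-fixed morphism $A\colon(12)3\to1(23)$. It satisfies* (U) *and* (P).

*Proof.* Let $w=(12)3$ and let $c$ be the cusp of $\Pi_{w,2}$ generated by $\beta^2_{1,2}$. By Theorem 1.2.2(b), $\sigma$ fixes a second cusp $c'$. According to the type of $c'$, define a word $w'$ and morphisms $\gamma^\nu$ with source $w'$:

| type of $c'$ | $w'$ | $\gamma^\nu$ | target for odd $\nu$ |
|---|---|---|---|
| $1$ | $(12)3$ | $\beta^\nu_{1,2}$ | $(21)3$ |
| $3$ | $1(23)$ | $\beta^\nu_{2,3}$ | $1(32)$ |
| $\infty$ | $(13)2$ | $\beta^\nu_{13,2}$ | $2(13)$ |

Let $I$ be the cusp of $\Pi_{w',2}$ generated by $\gamma^2$. Choose $g\colon w\to w'$ with $d_2g=\mathrm{id}_{13}$. After multiplying $g$ by an element of $\Pi_{w,2}$, we may assume that $c'=g^{-1}Ig$.

Both $c'$ and $I$ are preserved by $\sigma$. Hence the element $\sigma(g)g^{-1}$ of $\Pi_{w',2}$ normalizes $I$. By Lemma 5.1.1, $\sigma(g)=\gamma^{2\nu}g$ for some $\nu\in\widehat{\mathbb Z}$. Let $A=\gamma^\nu g$. Then
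$$\sigma(A)=\gamma^{-\nu}\gamma^{2\nu}g=A.$$

By Lemma 4.1.2, the target of $A$ is $(12)3$ or $1(23)$. In the first case $w'=w$, the exponent $\nu$ is even, and $A$ is the identity. This gives $g\in c$ and $c'=c$, a contradiction. So the target is $1(23)$.

The two sides of (U), and the two sides of (P), are $\sigma$-fixed morphisms with the same source and target. They agree by Lemma 4.1.2. ∎

### 4.3 The braiding

The hexagon equations cannot be proved in the same way, because $\sigma$ does not fix $\beta^\mu$. In the pro-unipotent setting they follow from the pentagon, by Furusho [Fu], but we know of no profinite version of that theorem.

Instead, we introduce two extra strands that play the role of a pair of complex conjugate points. The motivation is the description of the Swiss-cheese operad in terms of half braidings, for which see Idrissi [Id].

Let $a$ and $b$ be two new letters, let $e=(ab)$, and let $\tau$ be the relabeling that exchanges $a$ and $b$. Let $\mathcal E(T)$ be the full subgroupoid of $\mathcal B(T\sqcup\{a,b\})$ on the words that contain $e$ as a subword. For such a word $w$, put
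$$h_w=\beta_{a,b}\colon w\to\tau w.$$
For a morphism $g\colon w\to w'$ of $\mathcal E(T)$, define
$$s(g)=h_{w'}^{-1}\,\tau\sigma(g)\,h_w.$$
The maps $\tau$ and $\sigma$ are commuting involutions, and $\tau\sigma(h_w)=h_w^{-1}$. Therefore $s$ is an involution of $\mathcal E(T)$ which is the identity on objects.

The morphism $h_w$ is obtained by substituting $\beta$ into an identity morphism, and substitution is a functor of both variables. Hence, for $g$ in $\mathcal E$, for $k$ in $\mathcal B$ not involving $a$ or $b$, and for a letter $t\neq a,b$,
$$s(k\circ_tg)=\sigma(k)\circ_ts(g),\qquad s(g\circ_tk)=s(g)\circ_t\sigma(k).\tag{4.3.1}$$
In particular, $s$ commutes with $d_t$ for $t\in T$. By Lemma 2.2.1, $s$ acts on $\Pi_{w,t}$ as a peripheral involution with multiplier $-1$. It exchanges the cusps of type $a$ with those of type $b$.

**Lemma 4.3.1.** *The words $e$, $e1$ and $e(12)$ have no non-trivial $s$-fixed automorphisms.*

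*Proof.* The involution $s$ inverts $\mathrm{Aut}(e)\cong\widehat{\mathbb Z}$. By (4.3.1), it fixes the cusp of $\Pi_{e1,1}$ generated by $\beta^2_{e,1}$ and the cusp of $\Pi_{e(12),2}$ generated by $\beta^2_{1,2}$. By Theorem 1.2.2(c), it fixes no non-trivial element of either group. Now apply (2.2.1) twice. ∎

**Lemma 4.3.2.** *There is an $s$-fixed morphism $\psi\colon e1\to1e$.*

*Proof.* Let $c$ be the cusp of $\Pi_{e1,1}$ generated by $\beta^2_{e,1}$. By Theorem 1.2.2(b), $s$ fixes a second cusp $c'$. Since $s$ exchanges the types $a$ and $b$, the cusp $c'$ has type $\infty$. So $c'=g^{-1}cg$ for some $g\in\Pi_{e1,1}$ that is not in $c$.

The element $s(g)g^{-1}$ normalizes $c$, so it equals $\beta^{2\nu}_{e,1}$ for some $\nu$. By (4.3.1), $s(\beta^\nu_{e,1})=\beta^{-\nu}_{e,1}$. Therefore
$$\psi=\beta^\nu_{e,1}\,g$$
is fixed by $s$. If $\nu$ were even, Lemma 4.3.1 would give $\psi=1$, and so $g\in c$. Hence $\nu$ is odd, and the target of $\psi$ is $1e$. ∎

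Deleting the strand $b$ from $\psi$ gives a morphism $a1\to1a$. Define the odd element $\mu$ of $\widehat{\mathbb Z}$ by
$$d_b\psi=\beta^\mu_{a,1}.$$

**Proposition 4.3.3.** *The pair $(A,\beta^\mu)$ satisfies* (H$_+$) *and* (H$_-$).

*Proof.* Write $\psi_u\colon eu\to ue$ for the result of substituting a word $u$ for the letter $1$ in $\psi$. Consider the composite
$$e(12)\xrightarrow{A^{-1}_{e,1,2}}(e1)2\xrightarrow{\ \psi_1\ }(1e)2\xrightarrow{A_{1,e,2}}1(e2)\xrightarrow{\ \psi_2\ }1(2e)\xrightarrow{A^{-1}_{1,2,e}}(12)e.$$
By (4.3.1), each of these five morphisms is fixed by $s$, and so is $\psi_{12}\colon e(12)\to(12)e$. By Lemma 4.3.1, the composite equals $\psi_{12}$.

Deleting the strand $b$ from this equation gives
$$\beta^{\mu}_{a,12}=A^{-1}_{1,2,a}\,\beta^{\mu}_{a,2}\,A_{1,a,2}\,\beta^{\mu}_{a,1}\,A^{-1}_{a,1,2}.$$
After relabeling, this is (H$_+$). The automorphism $\sigma$ fixes $A$ and sends $\beta^\mu$ to $\beta^{-\mu}$. Applying it to (H$_+$) gives (H$_-$). ∎

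### 4.4 Proofs of the main results

*Proof of Theorem 1.2.1.* Let $G$ be a non-trivial finite subgroup of $\widehat{GT}$. By Lemma 4.1.1, the kernel of $\chi$ contains no element of prime order, so $\chi$ embeds $G$ in $\widehat{\mathbb Z}^\times$. By the same lemma, the only element of prime order in the image is $-1$. So $G$ is a cyclic $2$-group. Since $-1$ is not a square in $\mathbb Z_2$, the group $G$ has order two. Let $\sigma$ be its generator.

By Propositions 4.2.1 and 4.3.3 and Theorem 2.1.1, there is an endomorphism $\phi$ of $\mathcal B$ with $\phi(\alpha)=A$ and $\phi(\beta)=\beta^\mu$. We have
$$\sigma\phi(\alpha)=A=\phi\iota(\alpha),\qquad \sigma\phi(\beta)=\beta^{-\mu}=\phi\iota(\beta).$$
Hence $\sigma\phi=\phi\iota$. By Theorem 1.2.3, $\phi$ is in $\widehat{GT}$, and $\sigma=\phi\iota\phi^{-1}$. ∎

*Proof of Corollary 1.2.4.* Hoshi, Minamide and Mochizuki [HMM] prove that, for $m\ge5$, the natural actions give an isomorphism
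$$\widehat{GT}\times\mathfrak S_m\cong\mathrm{Out}(\widehat\Gamma_{0,m}).$$
Apply Theorem 1.2.1 to the projection of a finite subgroup to the first factor. ∎

*Proof of Corollary 1.2.5.* The reduction of $\chi$ modulo $4$ is a retraction of $\widehat{GT}$ onto $\langle\iota\rangle$. So restriction to $H^*(\langle\iota\rangle,\mathbb F_2)$, a polynomial ring on one generator, is surjective. By Theorem 1.2.1, it remains to show that a class $\xi$ of positive degree which vanishes on all finite subgroups is nilpotent. We recall the standard reduction to finite groups.

The class $\xi$ is inflated from a class $\bar\xi$ on a finite quotient $Q$. An elementary abelian $p$-subgroup of $Q$ on which $\bar\xi$ is non-zero does not lift isomorphically to $\widehat{GT}$. By compactness, there is a larger finite quotient $Q'$ to which none of these subgroups lifts.

An elementary abelian $p$-subgroup of $Q'$ splits over its image in $Q$. Hence the inflation of $\bar\xi$ to $Q'$ vanishes on every such subgroup. By Quillen's theorem [Q], a class with this property in the cohomology of a finite group is nilpotent. ∎

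## 5 Appendix: Background on profinite groups

### 5.1 Free and virtually free groups

A discrete group is *good* if it has the same cohomology as its profinite completion for all finite coefficient modules. Finitely generated free groups are good. Iterated extensions of such groups, and finite extensions of these, are also good (Serre [Se, Section I.2.6]). In particular, the braid group $B_n$ is good. Since $B_n$ has finite cohomological dimension, so does $\widehat B_n$. Therefore $\widehat B_n$ is torsion free.

**Lemma 5.1.1.** *Let $\Pi$ be a punctured sphere group and let $g\in\Pi$. Then $I_i\cap gI_jg^{-1}=1$ unless $i=j$ and $g\in I_i$.*

*Proof.* Since $k\geq3$, any two of the elements $x_i$ belong to a common basis of $\Pi$. The claim is then the corresponding property of the factors of a free profinite product (Ribes and Zalesskii [RZ, Theorem 9.1.12]). ∎

**Theorem 5.1.2** (Scheiderer [S1]). *Let $G$ be a profinite group of finite virtual cohomological dimension $d$ that contains no copy of $\mathbb Z/p\times\mathbb Z/p$. Let $A$ be a discrete $p$-primary torsion $G$-module. For $n>d$, the restriction map*
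$$H^n(G,A)\to\prod_PH^n(N_G(P),A)$$
*is injective with dense image. Here $P$ runs over representatives of the conjugacy classes of subgroups of order $p$.*

**Theorem 5.1.3** (Scheiderer [S2]). *Let $F$ be a free pro-$p$ group of finite rank. The subgroup fixed by a finite $p$-group of automorphisms of $F$ is a free factor of $F$.*

### 5.2 Cohomology with profinite coefficients

For a profinite set $X=\lim X_i$, let $\mathbb Z_2[[X]]=\lim\mathbb Z_2[X_i]$, and define $\mathbb F_2[[X]]$ similarly. For a profinite $\mathbb Z_2[[G]]$-module $A$, we set
$$H^n(G,A)=\mathrm{Ext}^n_{\mathbb Z_2[[G]]}(\mathbb Z_2,A),$$
computed from a resolution by projective profinite modules. For finite $A$ this is the usual continuous cohomology. Shapiro's lemma holds for closed subgroups, and projective dimension can be tested on finite modules. See Brumer [Br] and Symonds and Weigel [SW].

We use the Hochschild–Serre spectral sequence only for an open normal subgroup and for a finite direct factor. In both cases the usual double complex gives it for profinite coefficients.

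**Lemma 5.2.1.** *Let $S$ have order two and let $X$ be a profinite $S$-set. For $m>0$, there are natural isomorphisms*
$$H^m(S,\mathbb Z_2[[X]])\cong\begin{cases}\mathbb F_2[[X^S]]&m\text{ even}\\0&m\text{ odd,}\end{cases}\qquad H^m(S,\mathbb Z_2[[X]]^-)\cong\begin{cases}0&m\text{ even}\\\mathbb F_2[[X^S]]&m\text{ odd.}\end{cases}$$

*Proof.* If $X$ is finite, the free orbits contribute nothing in positive degrees. So the inclusion of $X^S$ induces an isomorphism, and the formulas follow. In general, write $X$ as an inverse limit of finite $S$-sets $X_i$. Then $X^S=\lim X_i^S$, and the cohomology of a finite group commutes with inverse limits of profinite modules. ∎

**Lemma 5.2.2.** *Let $C$ be a profinite group. The space $\mathbb F_2[[C]]^C$ has dimension at most one. It has dimension one if every finite quotient of $C$ has odd order. If $C$ maps onto $\mathbb Z_2$, then $\mathbb Z_2[[C]]^C=0$.*

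*Proof.* Let $R$ be $\mathbb F_2$ or $\mathbb Z_2$. For an open normal subgroup $V$, the module $R[C/V]^C$ is free of rank one on the sum of the group elements. For $V'\subseteq V$, the transition map is multiplication by $[V:V']$. All three claims follow by passing to the limit. ∎
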